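\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hn}{\widehat{\nabla}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{\bfseries Shock development from a caustic in a weakly hyperbolic gas:
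the birth of the Zel'dovich pancake}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We solve the shock development problem for the full compressible Euler
equations at zero initial temperature. The result holds in every dimension, for
every adiabatic exponent $\gamma>1$ and without symmetry, for data that are
analytic near a nondegenerate first caustic. The density blows up at the
caustic, and we continue the flow as an entropy solution which conserves energy
and does not concentrate mass. It contains a thin lens of hot gas bounded by two
shocks of infinite Mach number, the \emph{pancake} predicted by Zel'dovich in
1970. In Lagrangian variables the two shocks form one analytic interface between
a weakly hyperbolic cold zone and a hot zone, and the continuation is unique in
this class. We solve the cold zone first and map the interface onto a fixed
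surface. The linearized problem is a dissipative acoustic layer coupled to one
scalar unknown. A dissipation inequality inverts it without loss of derivatives
in a Banach algebra of power series.
\end{abstract}

\section{Introduction}

A gas at zero temperature has no pressure, and its particles move on straight
lines until they meet. At the first meeting point, a \emph{caustic}, the gas is
typically compressed in one direction only. Zel'dovich \cite{Z} predicted that a
flat lens of hot gas appears there and grows by accretion through two strong
shocks. This lens, the \emph{pancake}, is a basic object in the theory of the
large-scale structure of the universe \cite{SZ,ASZ,ShZ}.

Its profile was computed to leading order, in planar geometry, by Zel'dovich and
Sunyaev \cite{Z,SZ}. The mathematical theory has mostly followed another route,
in which the pressure stays zero and colliding particles stick together
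\cite{ERS,BG}. Mass then concentrates on a surface and kinetic energy is lost.
In an ideal gas this energy becomes heat, and the pancake has to be found as a
solution of the full Euler equations.

Two features separate this question from the usual shock development problem.

First, the shocks are \emph{strong from birth}. In a warm gas, a shock starts
with zero strength from a point where the state is continuous. Here the density
is infinite at the singular point, the compression ratio is
$(\gamma+1)/(\gamma-1)$ at once, and the pressure jumps from zero to a positive
value.

Second, the equations \emph{degenerate on both sides}. Ahead of the shocks they
are only weakly hyperbolic. Behind them, the sound speed vanishes and the density
stays infinite on a material surface inside the lens.

We address the following question.
\begin{quote}
\emph{Given a cold flow with a nondegenerate first caustic, is there an entropy
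solution of the Euler equations that continues it by a pancake, and is this
pancake determined by the data?}
\end{quote}

Our starting point is the treatment by Amirat, Andrieu, Bajodek and Valentin
\cite{AABV} of a shock between a pressureless zone and a compressed zone in a
settler. In their analysis, the weakly hyperbolic zone receives nothing from the
interface and is solved first. The interface is isolated by the
Rankine--Hugoniot relations and made fixed, and the linearization is read as a
dissipative layer coupled to a scalar. Their interface is one-dimensional and is
present from the start. We apply this scheme at the point where the interface is
born. No feedback is involved here.

The results are as follows.
\begin{enumerate}[label=(\arabic*),leftmargin=2em,itemsep=2pt]
\item For data that are analytic near the caustic, the pancake exists and is
unique among piecewise analytic Lagrangian flows. We give its shape and its
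initial pressure (Theorem~\ref{thm:main}). The flow may have vorticity.
\item The rim of the pancake is determined by the cold flow alone
(Lemma~\ref{lem:rim}). This reduces the problem to a system with analytic
coefficients on a fixed domain.
\item The linearized hot layer satisfies a dissipation inequality for every
$\gamma>1$ (Proposition~\ref{prop:diss}). It excludes resonances at all orders of
the Taylor expansion, with bounds that give convergence.
\end{enumerate}
The solution is constructed for a short time after the caustic. Analyticity is
used in an essential way, and we do not claim uniqueness among all weak
solutions.

The closest earlier results fall into four groups.
\begin{itemize}[leftmargin=1.5em,itemsep=2pt]
\item \emph{Shock development.} It was carried out by Lebaud \cite{L} in one
dimension, in \cite{Y,CL} in spherical symmetry, and in \cite{BDSV} in azimuthal
symmetry. Christodoulou \cite{C} treats flows without symmetry, for the
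restricted problem that neglects the jumps of entropy and vorticity. These works
require a positive sound speed at the singular point.
\item \emph{Strong shocks in a cold gas.} Guderley's converging shock is
constructed in \cite{JLS}, is reached from classical data in \cite{CSV}, and is
shown to be stable in \cite{Ci}. These flows are radial, and their shock is not
born at a caustic.
\item \emph{Shocks as free boundaries.} The theories of \cite{LY,M}, and the
convergent expansions of Harabetian \cite{H}, start from an existing
discontinuity between nondegenerate states.
\item \emph{Analytic singular problems.} We compensate tangential derivatives by
a gain in the degree, as is done for Fuchsian equations \cite{BaG}. Banach
algebras of power series are a classical tool for Goursat problems \cite{W}.
\end{itemize}
We know of no earlier existence proof for the pancake with general analytic data,
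even in one dimension.

Throughout, $x=(y,z)\in\R^{d-1}\times\R$ and the velocity is $v=(u,w)$.
Variables used as subscripts denote derivatives. The signs $-$ and $+$ refer to
the cold and hot zones, and $[f]=f^+-f^-$. We put
\[
 \beta=\frac{\gamma-1}{\gamma+1}\in(0,1),\qquad
 \kappa=\frac{2(\gamma-1)}{\gamma}\in(0,2).
\]

\section{Problem statement}

\subsection{The Euler equations at zero temperature}

The equations of an ideal gas are
\begin{equation}\label{eq:euler}
\left\{\begin{aligned}
 &\partial_t\rho+\dv(\rho v)=0,\\
 &\partial_t(\rho v)+\dv(\rho v\otimes v)+\nabla_xp=0,\\
 &\partial_t(\rho E)+\dv\bigl((\rho E+p)v\bigr)=0,
\end{aligned}\right.
\qquad E=\frac{|v|^2}{2}+\frac{p}{(\gamma-1)\rho}.
\end{equation}
Since the specific entropy is $-\infty$ where $p=0$, we write the entropy
inequality as
\begin{equation}\label{eq:entropy}
 \partial_t\bigl(\rho\,\chi(p\rho^{-\gamma})\bigr)
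 +\dv\bigl(\rho v\,\chi(p\rho^{-\gamma})\bigr)\ge0
 \quad\text{for all nondecreasing }\chi\in C^1([0,\infty)).
\end{equation}
At $p=0$ the flux Jacobian in a direction $\xi$ has the single eigenvalue
$v\cdot\xi$ and is not diagonalizable. The solution with data $(\rho_0,v_0,0)$ is
\[
 X^-(t,a)=a+tv_0(a),\qquad J=\det\nabla_aX^-,\qquad
 \rho=\rho_0/J,\quad v=v_0,\quad p=0,
\]
where the fields are evaluated at the position $X^-(t,a)$ of the particle $a$.

\begin{assumption}[Nondegenerate first caustic]\label{ass}
The functions $\rho_0>0$ and $v_0$ are $C^1$, and $\rho_0$, $v_0$, $\nabla_av_0$
are bounded. There is a point $(t_*,a_*)$, $t_*>0$, such that:
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item $J(t_*,a_*)=0$, and $J$ has a positive lower bound on
$[0,t_*]\times\R^d$ outside each neighbourhood of $(t_*,a_*)$;
\item at $(t_*,a_*)$, $J_t<0$ and $\nabla_a^2J$ is positive definite;
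\item $\rho_0$ and $v_0$ are real analytic near $a_*$.
\end{enumerate}
\end{assumption}

By (i), $\nabla_aJ(t_*,a_*)=0$. Condition (ii) says that $-1/t_*$ is a simple
eigenvalue of $\nabla_av_0(a_*)$ and that this eigenvalue has a nondegenerate
minimum at $a_*$. In particular $\nabla_aX^-(t_*,a_*)$ has rank $d-1$. We denote
by $e$ a unit vector in its kernel, and by $\nu$ a unit normal to its range.

\subsection{Admissible continuations}

\begin{definition}[Admissible continuation]\label{def}
Let $T(a)$, $X^+(t,a)$ and $p^+(t,a)$ be real analytic germs at $a_*$ and
$(t_*,a_*)$, with $T(a_*)=t_*$, $p^+(t_*,a_*)>0$ and $X^+=X^-$ on the interface
$t=T(a)$. Put $(X,p)=(X^-,0)$ for $t\le T(a)$ and $(X,p)=(X^+,p^+)$ for $t>T(a)$.
The germs form an \emph{admissible continuation} if, near $(t_*,a_*)$,
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item $(t,a)\mapsto(t,X)$ is a homeomorphism onto an open set, and
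$\det\nabla_aX>0$ almost everywhere;
\item the fields $\rho_0/\det\nabla_aX$, $X_t$ and $p$, carried to the point $X$,
solve \eqref{eq:euler} in the sense of distributions.
\end{enumerate}
\end{definition}

Thus $T(a)$ is the time at which the particle $a$ is heated. The definition
prescribes neither the shape of the hot zone nor a self-similar behaviour.

\begin{theorem}[Birth of the pancake]\label{thm:main}
Let $d\ge1$ and $\gamma>1$, and let Assumption~\ref{ass} hold. There is exactly
one admissible continuation. It has the following properties, for some
$\delta>0$.
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item \emph{(Entropy solution.)} Together with the cold flow, it defines a weak
solution of \eqref{eq:euler}--\eqref{eq:entropy} on $[0,t_*+\delta)\times\R^d$.
The fields $v$ and $p$ are bounded, and $\rho\in L^\infty_tL^r_{\rm loc}$ for
$1\le r<3/2$.
\item \emph{(Shape.)} In a suitable Galilean frame, the hot zone at time $t>t_*$
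is
\[
 \{t_0(y)<t,\ z_1(t,y)<z<z_2(t,y)\},\qquad
 z_2-z_1=(c+o(1))\,(t-t_0(y))^{3/2}
\]
as $t\downarrow t_*$. Here $c>0$, and $t_0$ is analytic, independent of
$\gamma$, with nondegenerate minimum $t_*$. In the hot zone, $\rho$ is comparable
to $|z-z_0(t,y)|^{-2/3}$ for an analytic function $z_0$.
\item \emph{(Pressure.)} As $t\downarrow t_*$, the pressure in the hot zone tends
uniformly to
\begin{equation}\label{eq:pstar}
 p_*=\frac{(\gamma+2)\,\rho_0(a_*)\,(\nu\cdot e)^2}
 {t_*^2\;e\cdot\nabla_a^2J(t_*,a_*)\,e}.
\end{equation}
\end{enumerate}
\end{theorem}

The proof is completed in Section~\ref{sec:proof}.

\section{Fixed-domain reformulation and the limit problem}

\subsection{The cold zone}

We use one material coordinate $m$ and the Eulerian coordinates $y$, as in
Starr's quasi-Lagrangian description \cite{S}. The particles with label $m$ lie
on a graph $z=h(t,m,y)$. From now on $\nabla$ is the gradient in $y$, and
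\[
 \mu=\rho h_m,\qquad V=1/\rho=h_m/\mu,\qquad
 D=\partial_t+u\cdot\nabla,\qquad w=Dh .
\]

\begin{lemma}[Adapted label]\label{lem:chart}
After a translation of $(t_*,a_*)$ to the origin, a change of Galilean frame and
a change of units, there is an analytic label $m(a)$ such that $(t,m,y)$ are
analytic coordinates on the $(t,a)$-space, centred at the origin, for the cold
flow. The functions $h^-,u^-,\mu^-$ are analytic, with $u^-(0)=0$,
$\nabla h^-(0)=0$, $\mu^-(0)=1$, and
\begin{equation}\label{eq:cold}
 h^-_m=m^2A-(t-t_0(y))B,\qquad A(0)=\gamma+2,\quad B(0)=1 .
\end{equation}
Here $A,B,t_0$ are analytic, and $t_0$ has the nondegenerate minimum $t_0(0)=0$.
Near the origin, $\{h^-_m=h^-_{mm}=0\}=\{m=0,\ t=t_0(y)\}$.
\end{lemma}

The proof is given in Appendix~\ref{app:chart}. Let $h^c(t,y)=h^-(t,0,y)$.
Integration of \eqref{eq:cold} in $m$ gives analytic functions $A_1,B_1$ with
\begin{equation}\label{eq:cold1}
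 h^--h^c=m^3A_1-m(t-t_0)B_1,\qquad A_1(0)=\frac{\gamma+2}{3},\quad B_1(0)=1 .
\end{equation}

For an admissible continuation, $J(T(a),a)\ge0$ with equality at $a=0$. Hence
$\nabla_aT(0)=0$, and therefore $\nabla_aX^+(0)=\nabla_aX^-(0)$. So $(t,m,y)$ are
also analytic coordinates for the hot flow. The two charts agree on the
interface, which becomes an analytic graph $t=T(m,y)$ with $\dd T(0)=0$. The hot
zone lies above it. We drop the sign $+$ from now on.

\subsection{The interface}

On the interface, let
\[
 j=\mu^-(1-u^-\cdot\nabla T)>0,\qquad
 N=(N',N_d)=\bigl(h^-_m\nabla T-T_m\nabla h^-,\ T_m\bigr).
\]

\begin{lemma}[Rankine--Hugoniot]\label{lem:RH}
Let $T$ and the hot fields $h,u$, $\mu>0$, $p>0$ be analytic, with $T(0)=0$,
$\dd T(0)=0$ and $[h]=0$. Suppose that the glued map $(t,m,y)\mapsto(t,y,h)$ is a
homeomorphism with $h_m>0$ almost everywhere. The glued flow solves
\eqref{eq:euler} if and only if
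\begin{equation}\label{eq:hot}
\begin{aligned}
 &p_m+\mu Dw=0, && Du+(Dw)\nabla h+V\nabla p=0,\\
 &D\mu+\mu\nabla\cdot u=0, && D(p^{1/\gamma}V)=0
\end{aligned}
\end{equation}
in the hot zone and, on the interface,
\begin{equation}\label{eq:RH}
 \mu(1-u\cdot\nabla T)=j,\qquad j[v]=pN,\qquad V=\beta V^- .
\end{equation}
These relations imply
\begin{equation}\label{eq:RHp}
 p|N|^2=(1-\beta)j^2V^- .
\end{equation}
If $T_m\not\equiv0$, then \eqref{eq:RHp} can replace the relation $j[w]=pN_d$ in
\eqref{eq:RH}.
\end{lemma}

\begin{proof}
The glued map is Lipschitz. By the change of variables formula, each left-hand
side $\partial_tF_0+\dv(F',F_d)$ of \eqref{eq:euler} is the push-forward of
\[
 \partial_t(h_mF_0)+\nabla\cdot(h_mF')+\partial_m(F_d-F'\cdot\nabla h-F_0h_t).
\]
For mass, horizontal momentum, vertical momentum and energy, these expressions
are
\begin{gather*}
 \mu_t+\nabla\cdot(\mu u),\qquad
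 (\mu u)_t+\nabla\cdot(\mu u\otimes u)+\nabla(h_mp)-(p\nabla h)_m,\\
 (\mu w)_t+\nabla\cdot(\mu wu)+p_m,\qquad
 (\mu E)_t+\nabla\cdot(\mu Eu+h_mpu)+(ph_t)_m .
\end{gather*}
All densities and fluxes are analytic up to the interface on each side, even
where $h_m=0$. The four expressions are therefore measures, and each vanishes if
and only if its push-forward by the homeomorphism does. Their absolutely
continuous parts give \eqref{eq:hot}, by the usual manipulations for smooth
flows. Their parts on the interface give
\[
 [\mu(1-u\cdot\nabla T)]=0,\qquad j[v]=pN,\qquad j[E]=p\,v\cdot N .
\]
Here we used that $N$ has the same value on both sides, since $[h]=0$ implies
$[h_m]=-[h_t]T_m$ and $[\nabla h]=-[h_t]\nabla T$.

Given the first relation, $jV+v\cdot N=h_m+T_mh_t$ on both sides. This is a
derivative of $h$ along the interface, so
\begin{equation}\label{eq:kin}
 [v]\cdot N=-j[V].
\end{equation}
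Given the second relation, the third reads $jV/(\gamma-1)=[v]\cdot N/2$. By
\eqref{eq:kin} this is $V=\beta V^-$, and \eqref{eq:RHp} follows. Conversely,
\eqref{eq:RHp}, \eqref{eq:kin}, $V=\beta V^-$ and $j[u]=pN'$ give
$(j[w]-pT_m)T_m=0$, and we conclude by analyticity.
\end{proof}

\begin{lemma}[Position of the rim]\label{lem:rim}
For every admissible continuation there are analytic functions $\eta(m,y)$ and
$k(t,m,y)>0$ such that
\begin{equation}\label{eq:ansatz}
 T=t_0(y)+m^2(1+\eta),\quad 1+\eta(0)\ne0,\qquad
 V=m^2kp^{-1/\gamma},\quad Dk=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $Q(m,y)=h^-_m(T,m,y)$. By \eqref{eq:RHp}, $|N|^2$ is a positive analytic
multiple of $Q$. On the other hand,
\[
 |N|^2=T_m^2(1+|\nabla h^-|^2)
 +Q\bigl(Q|\nabla T|^2-2T_m\nabla T\cdot\nabla h^-\bigr),
\]
and the last bracket vanishes at the origin. Hence $Q$ is a positive analytic
multiple of $T_m^2$. If $T_{mm}(0)=0$, this gives $Q(m,0)=O(m^4)$, whereas
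\eqref{eq:cold} gives $Q(m,0)=(\gamma+2)m^2+O(m^3)$. So $T_{mm}(0)\neq0$, and
$\{T_m=0\}$ is a graph over $y$. On this graph $Q=Q_m=0$, that is,
$h^-_m=h^-_{mm}=0$. By Lemma~\ref{lem:chart}, $m=0$ and $T=t_0$ there. This gives
the form of $T$, and shows that $Q/m^2$ is analytic and positive.

The field $D$ is transverse to the interface. Let $k$ solve $Dk=0$ with
$k=\beta p^{1/\gamma}Q/(m^2\mu^-)$ on it. Since $Dm=0$, the functions $m^2k$ and
$p^{1/\gamma}V$ solve the same transport problem, so they coincide.
\end{proof}

\subsection{The rescaled problem on a fixed domain}

We look for solutions of the form \eqref{eq:ansatz}. For $\eps>0$, replace
$(t,m,y,T)$ by $(\eps^2t,\eps m,\eps y,\eps^2T)$, and write
\[
 h=h^c+\eps^3H,\qquad u=u^-+\eps U,\qquad
 T=\eps^{-2}t_0(\eps y)+m^2(1+\eta).
\]
\emph{Convention.} The cold quantities $A,B,A_1,B_1,\mu^-,u^-,h^-,h^c$ are
differentiated before scaling, and are then evaluated at
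$(\eps^2t,\eps m,\eps y)$.

We next replace $t$ by
\[
 \tau=t-T(m,y)+m^2 .
\]
The hot zone becomes the fixed domain $\{\tau>m^2\}$. With
$\sigma=2\eta+m\eta_m$, the derivatives in $m$ and $y$ at fixed $t$, and the
material derivative, become
\[
 \partial_m-m\sigma\partial_\tau,\qquad
 \hn=\nabla-(\nabla T)\partial_\tau,\qquad
 D=\partial_\tau+\eps u\cdot\hn .
\]
Cold particles are not accelerated. So $\eps$ times the acceleration of a hot
particle is $(G',G_d)$, where
\[
 G'=DU+\eps^2(U\cdot\nabla)u^-,\qquad
 G_d=D^2H+G'\cdot\nabla h^c
 +\eps\bigl(h^c_{tt}+2u\cdot\nabla h^c_t+u\cdot\nabla^2h^c\,u\bigr).
\]
Equations \eqref{eq:hot} and $h_m=\mu V$ become
\begin{subequations}\label{eq:sys}
\begin{align}
 &p_m-\sigma mp_\tau+\mu G_d=0,\label{eq:s1}\\
 &H_m/m-\sigma H_\tau-m\mu kp^{-1/\gamma}=0,\label{eq:s2}\\
 &Dk=0,\\
 &D\mu+\eps^2\mu\,(\nabla\cdot u^-+\hn\cdot U)=0,\\
 &G'+(\nabla h^c+\eps^2\hn H)G_d+\eps^2m^2kp^{-1/\gamma}\hn p=0.\label{eq:s5}
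\end{align}
\end{subequations}
On the interface, the unscaled $h_m^-$ equals $\eps^2m^2q$ and $N=\eps m\widehat N$,
where
\[
 q=A-(1+\eta)B,\qquad
 \widehat N=\bigl(\eps^2mq\nabla T-(2+\sigma)\nabla h^-,\ 2+\sigma\bigr),
\]
and $j=\mu^-(1-\eps u^-\cdot\nabla T)$. By \eqref{eq:cold1} and
Lemma~\ref{lem:RH}, the conditions on $\tau=m^2$ are
\begin{subequations}\label{eq:bc}
\begin{align}
 &H-m^3\bigl(A_1-(1+\eta)B_1\bigr)=0,\label{eq:b1}\\
 &kp^{-1/\gamma}-\beta q/\mu^-=0,\label{eq:b2}\\
 &p|\widehat N|^2-(1-\beta)j^2q/\mu^-=0,\label{eq:b3}\\
 &\mu(1-\eps u\cdot\nabla T)-j=0,\label{eq:b4}\\
 &jU-mp\widehat N'=0.\label{eq:b5}
\end{align}
\end{subequations}
Let $Z=(p,H,k,\mu,U,\eta)$, and let $\cF(\eps,Z)$ be the list of the left-hand
sides of \eqref{eq:sys}--\eqref{eq:bc}.

\subsection{The limit problem and its linearization}

At $\eps=0$ we have
\[
 D=\partial_\tau,\quad G'=U_\tau,\quad G_d=H_{\tau\tau},\quad j=1,\quad
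 q=\gamma+1-\eta,\quad \widehat N=(0,2+\sigma),
\]
and $y$ is only a parameter. The equation $\cF(0,Z)=0$ has the solution
\begin{equation}\label{eq:model}
 \bar Z:\qquad p=\tfrac12,\quad H=\tfrac{\gamma-1}{3}m^3,\quad
 k=2^{-1/\gamma}(\gamma-1),\quad \mu=1,\quad U=0,\quad\eta=0 .
\end{equation}
This is the classical leading-order pancake \cite{Z,SZ}, a layer at rest with
constant pressure.

Let $(P,Y,2^{-1/\gamma}K,M,\widetilde U,\theta)$ be an increment of $Z$. In
$\partial_Z\cF(0,\bar Z)$, the equations for $M$ and $\widetilde U$ prescribe
their $\tau$-derivatives and their traces, and contain no other unknown. We solve
them first, and move the term $(\gamma-1)mM$ of the second equation to the
right-hand side. What remains is
\begin{equation}\label{eq:lin}
 P_m+Y_{\tau\tau}=f_1,\qquad Y_m/m-m(K-\kappa P)=f_2,\qquad K_\tau=f_3,
\end{equation}
with, on $\tau=m^2$,
\begin{equation}\label{eq:linbc}
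 Y+m^3\theta=g_1,\qquad K-\kappa P+\beta\theta=g_2,\qquad
 4P+2m\theta_m+(5-\beta)\theta=g_3 .
\end{equation}

\section{A dissipation inequality for the hot layer}

\subsection{Weighted spaces of power series}

Give $m$ the degree $1$ and $\tau$ the degree $2$. Let $\Pi_i$ be the space of
real homogeneous polynomials of degree $i$ in $(m,\tau)$, with $\Pi_i=\{0\}$ for
$i<0$. We measure them on the segment $\tau=1$, $|m|\le1$, which crosses the hot
zone from one shock to the other. With $\|\cdot\|$ the norm of $L^2(-1,1)$, let
\[
 |f|_n=(n+1)\|f\|+\|f_m\| .
\]
We write $f(1)$ for the value at $m=\tau=1$.

\begin{definition}[Function spaces]
For integers $-2\le b\le3$ and $0\le s\le2$, $\cA_b^s$ is the space of series
\[
 f=\sum_{n\ge0}\ \sum_{\alpha\in\mathbb N^{d-1}}f_{n,\alpha}(m,\tau)\,y^\alpha,
 \qquad f_{n,\alpha}\in\Pi_{n+b},
\]
with finite norm
\[
 \sum_{n,\alpha}\omega_{n,\alpha}(n+1)^s|f_{n,\alpha}|_n,\qquad
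 \omega_{n,\alpha}=\frac{n!\,\alpha!}{(n+|\alpha|)!}.
\]
Let $\cA_b=\cA_b^0$, and let $\cT_b^s\subset\cA_b^s$ consist of the series that
do not depend on $\tau$. With their natural norms, let
\begin{align*}
 \cB_b&=\{f\in\cA_b^1:\ f_\tau\in\cA_{b-2}\}\quad(b=0,1),&
 \cQ&=\{f\in\cA_0:\ mf\in\cB_1\},\\
 \cH&=\{f\in\cA_3^2:\ f_\tau\in\cB_1,\ f_m/m\in\cB_1\},&
 \cP&=\{f\in\cQ:\ f_m\in\cA_{-1}\}.
\end{align*}
\end{definition}

The definition of $\cH$ includes that $m$ divides $f_m$. Each of these spaces is
an $\ell^1$ sum, with weights $\omega_{n,\alpha}$, of finite-dimensional normed
spaces that depend only on $n$. In particular they are complete. The space $\cP$
controls $mp_\tau$ but not $p_\tau$, which reflects the vanishing of the sound
speed at $m=0$. Let
\[
 \tr f=f(m,m^2,y),\qquad If=\int_{m^2}^\tau f(m,\tau',y)\dd\tau' .
\]

\begin{lemma}[Calculus]\label{lem:calc}
The following operations are bounded.
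\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item The products $\cA_b^s\times\cA_{b'}^s\to\cA_{b+b'}^s$,
$\cB_0\times\cB_b\to\cB_b$ and $\cQ\times\cQ\to\cQ$.
\item The inclusions $\cA_{b+1}^s\subset\cA_b^s$ and
$\cB_1\subset\cB_0\subset\cQ$, and the derivatives
$\partial_{y_i}:\cA_b^{s+1}\to\cA_{b-1}^s$.
\item The traces $\tr:\cA_b^s\to\cT_b^s$ and $\tr:\cQ\to\cT_0^1$. For
$f\in\Pi_{n+b}$ we have $(n+1)^{1/2}|f(1)|\le C|f|_n$, and the two sides are
comparable if $f_\tau=0$.
\item The integration $I:\cA_b^s\to\cA_{b+2}^{s+1}$.
\end{enumerate}
Moreover, all the spaces embed continuously in the bounded holomorphic functions
on a fixed neighbourhood of the origin.
\end{lemma}

We prove this in Appendix~\ref{app:calc}. Since $f=\tr f+If_\tau$, the map
\begin{equation}\label{eq:transport}
 \cB_b\to\cA_{b-2}\times\cT_b^1,\qquad f\mapsto(f_\tau,\tr f),
\end{equation}
is an isomorphism.

\subsection{The dissipation inequality}

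\begin{proposition}[Dissipation]\label{prop:diss}
Let $n\ge0$, $\zeta\in[1,2]$ and $g\in\R$. Let $P\in\Pi_n$, $W\in\Pi_{n+1}$ and
$f,\tilde f\in\Pi_{n-1}$ satisfy
\begin{equation}\label{eq:layer}
 P_m+W_\tau=f,\qquad W_m+\kappa m^2P_\tau=m\tilde f,\qquad W(1)=\zeta P(1)+g .
\end{equation}
Put $R=|f|_n+|\tilde f|_n+(n+1)^{3/2}|g|$. Then, with $C$ depending only on
$\gamma$,
\begin{equation}\label{eq:diss}
 (n+1)\bigl(|W|_n+|mP|_n\bigr)+|W_\tau|_n+|mP_\tau|_n+|P_m|_n+|P|_n
 +(n+1)^{3/2}|P(1)|\le CR .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Volume terms.} The acoustic energy $\mathcal E=(W^2+\kappa m^2P^2)/2$
satisfies
\[
 \mathcal E_\tau+(PW)_m=Wf+mP\tilde f .
\]
It is homogeneous of degree $2n+2$. At $\tau=1$, Euler's identity therefore gives
$\mathcal E_\tau=(n+\frac32)\mathcal E-\frac12(m\mathcal E)_m$. Since
$\mathcal E$ is even in $m$ and $PW$ is odd,
\begin{equation}\label{eq:energy}
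 \bigl(n+\tfrac32\bigr)\int_{-1}^1\mathcal E\dd m+(2PW-\mathcal E)(1)
 =\int_{-1}^1(Wf+mP\tilde f)\dd m .
\end{equation}

\emph{Boundary terms.} We have $2\zeta-\zeta^2/2\ge3/2$ and $\kappa/2<1$. By
Young's inequality,
\[
 (2PW-\mathcal E)(1)
 =\Bigl(2\zeta-\frac{\zeta^2}{2}-\frac\kappa2\Bigr)P(1)^2
 +(2-\zeta)gP(1)-\frac{g^2}{2}\ \ge\ \frac14P(1)^2-\frac32g^2 .
\]
Since $\|f\|+\|\tilde f\|\le R/(n+1)$, \eqref{eq:energy} yields
\begin{equation}\label{eq:L2}
 (n+1)^2\bigl(\|W\|+\|mP\|\bigr)+(n+1)^{3/2}|P(1)|\le CR .
\end{equation}

\emph{Derivatives.} Euler's identities for $W$ and $P$, combined with
\eqref{eq:layer}, give at $\tau=1$
\begin{equation}\label{eq:matrix}
 \begin{pmatrix}2&-\kappa m^2\\-m^2&2\end{pmatrix}
 \begin{pmatrix}W_\tau\\ mP_\tau\end{pmatrix}
 =\begin{pmatrix}(n+1)W-m^2\tilde f\\ nmP-m^2f\end{pmatrix}.
\end{equation}
The determinant is $4-\kappa m^4\ge2$, so the inverse matrix is smooth on
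$[-1,1]$. By \eqref{eq:L2}, $\|W_\tau\|+\|mP_\tau\|\le CR/(n+1)$. By
\eqref{eq:layer}, the same bound holds for $\|P_m\|$ and $\|W_m\|$. It then holds
for $\sup|P|\le|P(1)|+\sqrt2\|P_m\|$, and so for $\|(mP)_m\|$. Hence
\[
 (n+1)\bigl(|W|_n+|mP|_n\bigr)+|P|_n\le CR .
\]
The right-hand side of \eqref{eq:matrix} is now bounded by $CR$ in the norm
$|\cdot|_n$. So are $W_\tau$, $mP_\tau$ and $P_m=f-W_\tau$.
\end{proof}

\section{Construction of the pancake}\label{sec:proof}

The unknown $Z=(p,H,k,\mu,U,\eta)$ and the ten components of $\cF$ will be taken
in
\begin{align*}
 \cX&=\cP\times\cH\times\cB_0\times\cB_0\times(\cB_1)^{d-1}\times\cT_0^2,\\
 \cY&=\cA_{-1}\times\cB_1\times\cA_{-2}\times\cA_{-2}\times(\cA_{-1})^{d-1}
 \times\cT_3^2\times\cT_0^1\times\cT_0^1\times\cT_0^1\times(\cT_1^1)^{d-1}.
\end{align*}

\subsection{The nonlinear map}

\begin{lemma}[No loss of derivatives]\label{lem:smooth}
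The map $\cF$ is analytic from a neighbourhood of $(0,\bar Z)$ in $\R\times\cX$
to $\cY$.
\end{lemma}

\begin{proof}
We check that $\cF$ is built from the operations of Lemma~\ref{lem:calc} and from
convergent power series in the Banach algebras $\cB_0$, $\cQ$, $\cT_0^1$ and
$\cT_0^2$.

\emph{Coefficients.} Since $t_0=O(|y|^2)$, $T\in\cT_0^2$ depends analytically on
$(\eps,\eta)$. As $m^2\eta\in\cT_2^2$, the functions $\nabla T$ and $\sigma$
belong to $\cT_0^1\subset\cB_0$. The elements $t=\tau+T-m^2$, $m$ and $y_i$ belong
to $\cB_0$. For small $\eps$, each cold quantity is thus a convergent power series
in $(\eps^2t,\eps m,\eps y)$, with values in $\cB_0$. On the interface, where
$t=T$, it has values in $\cT_0^2$. In particular $u\in\cB_0$. Finally
$p^{-1/\gamma}\in\cQ$ for $p$ near $1/2$.

\emph{Interior equations.} The operators $D$ and $\hn$ map $\cB_b$ to
$\cA_{b-2}$. They also map $\cH$ to $\cB_1$. Indeed $H_\tau\in\cB_1$, while
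$\nabla H\in\cA_2^1\subset\cA_1^1$ and $\nabla H_\tau\in\cA_0\subset\cA_{-1}$.
Hence $G',G_d\in\cA_{-1}$. The derivatives of $p$ occur only through
\[
 p_m\in\cA_{-1},\qquad mp_\tau\in\cA_{-1},\qquad m^2\hn p=m\hn(mp)\in\cA_0 .
\]
In \eqref{eq:s2}, $\mu kp^{-1/\gamma}\in\cQ$, so that
$m\mu kp^{-1/\gamma}\in\cB_1$. The five lines of \eqref{eq:sys} therefore lie in
the first five factors of $\cY$.

\emph{Interface conditions.} The left-hand side of \eqref{eq:b1} contains no
derivative of $\eta$ and lies in $\cT_3^2$. The functions $q,j,\widehat N$ and the
traces of $p,k,\mu,u$ lie in $\cT_0^1$, and $\tr U\in\cT_1^1$. This settles the
other four conditions.
\end{proof}

\subsection{Inversion of the linearized problem}

\begin{proposition}[Non-resonance at all orders]\label{prop:iso}
The operator $\partial_Z\cF(0,\bar Z):\cX\to\cY$ is an isomorphism.
\end{proposition}

\begin{proof}
By \eqref{eq:transport}, it remains to solve \eqref{eq:lin}--\eqref{eq:linbc}.
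This system preserves the indices $(n,\alpha)$ and does not depend on $\alpha$.
It is therefore enough to solve it for each $n$, with a bound independent of $n$.
The unknowns are then $P,K\in\Pi_n$, $\theta\in\R m^n$, and $Y\in\Pi_{n+3}$ with
$Y_m$ divisible by $m$. By Lemma~\ref{lem:calc}(c), the norm of the data is
comparable to
\begin{multline*}
 R_0=|f_1|_n+(n+1)|f_2|_n+|\partial_\tau f_2|_n+|f_3|_n\\
 +(n+1)^{5/2}|g_1(1)|+(n+1)^{3/2}\bigl(|g_2(1)|+|g_3(1)|\bigr).
\end{multline*}
We first estimate a given solution.

\emph{Step 1: elimination of the interface.} Let $W=Y_\tau$. Differentiating the
second equation of \eqref{eq:lin} in $\tau$, we obtain the two differential
equations of \eqref{eq:layer}, with $f=f_1$ and
$\tilde f=\partial_\tau f_2+mf_3$. On the interface,
\[
 (\tr Y)_m=Y_m+2mW,\qquad Y_m=mf_2+m^2(g_2-\beta\theta).
\]
The derivative of the first condition of \eqref{eq:linbc}, and the third
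condition, thus give at $m=\tau=1$
\begin{equation}\label{eq:two}
 2W+(n+3-\beta)\theta=(n+3)g_1-g_2-f_2,\qquad
 4P+(2n+5-\beta)\theta=g_3 .
\end{equation}
Eliminating $\theta$, we find $W(1)=\zeta_nP(1)+g$, where
\[
 \zeta_n=\frac{2(n+3-\beta)}{2n+5-\beta}\in(1,2),\qquad
 (n+1)^{3/2}|g|\le CR_0 .
\]
The bound on $g$ uses Lemma~\ref{lem:calc}(c) for $f_2(1)$.

\emph{Step 2: the estimate.} Proposition~\ref{prop:diss} applies with
$R\le CR_0$. It bounds $P$ in $\cP$ and $W$ in $\cB_1$ by $CR_0$. The second
relation of \eqref{eq:two} gives $(n+1)^{5/2}|\theta(1)|\le CR_0$, which bounds
$\theta$ in $\cT_0^2$. Next,
\[
 K=g_2+\kappa\tr P-\beta\theta+If_3,\qquad Y=g_1-m^3\theta+IW .
\]
By Lemma~\ref{lem:calc}, $K$ is bounded in $\cB_0$ and $Y$ in $\cA_3^2$. Finally
$Y_m/m=f_2+m(K-\kappa P)$ is bounded in $\cB_1$, so $Y$ is bounded in $\cH$.

\emph{Step 3: solvability.} By Step 2 the system is injective. Let
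$d_i=\dim\Pi_i$, so that $d_i=\lfloor i/2\rfloor+1$ for $i\ge-2$. Let $\iota=0$
for even $n$ and $\iota=1$ for odd $n$. The divisibility condition removes one
monomial from $\Pi_{n+3}$ if $n$ is even, and none otherwise. So $Y$ has
$d_{n+1}+\iota$ coefficients, and there are $2d_n+d_{n+1}+1+\iota$ unknowns. The
number of equations is $d_{n-1}+d_{n+1}+d_{n-2}+3$. The two numbers agree, because
$d_{n-1}=d_n-1+\iota$ and $d_{n-2}=d_n-1$. Hence the system is bijective.
\end{proof}

\subsection{Proof of the main theorem}

By Lemma~\ref{lem:smooth}, Proposition~\ref{prop:iso} and the implicit function
theorem, there is a neighbourhood $\mathcal O$ of $\bar Z$ in $\cX$ such that, for
all small $\eps$, the equation $\cF(\eps,Z)=0$ has exactly one solution
$Z_\eps\in\mathcal O$. Moreover $Z_\eps\to\bar Z$ as $\eps\to0$.

\paragraph*{Existence.} Fix a small $\eps>0$. The components of $Z_\eps$ are
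analytic near the origin, and $p,k,\mu,q,1+\eta$ are positive there. Undoing the
changes of variables, we obtain analytic functions $T,h,u,\mu,p$. They satisfy
\eqref{eq:ansatz}, \eqref{eq:hot}, $[h]=0$ and the jump relations of
Lemma~\ref{lem:RH}, in the form that uses \eqref{eq:RHp}.

In the hot zone, $h_m=m^2\mu kp^{-1/\gamma}$. In the cold zone $t\le T$, we have
$h^-_m\ge h^-_m|_{t=T}=m^2q$, because $h^-_{mt}<0$. The glued function is thus
continuous, with
\begin{equation}\label{eq:mono}
 h_m\ge c_0m^2,\qquad c_0>0 .
\end{equation}
It is strictly increasing in $m$, so $(t,m,y)\mapsto(t,y,h)$ is a homeomorphism
onto a neighbourhood of the origin. By Lemma~\ref{lem:RH}, the glued flow solves
\eqref{eq:euler} in the whole of this neighbourhood, which includes the rim and
the surface $m=0$.

Each cold trajectory meets the interface transversally, at a time that is
analytic in $a$. We continue it by $\dot y=u$ and $z=h$, with $m$ fixed. This
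defines an analytic map $X^+$. The density of the image of $\rho_0\dd a$ in the
variables $(m,y)$ solves the same continuity equation as $\mu$, with the same jump
relation, so it equals $\mu$. We have obtained an admissible continuation.

\paragraph*{Uniqueness.} Take any admissible continuation. By
Lemmas~\ref{lem:RH} and~\ref{lem:rim}, it gives an analytic germ $Z$ solving
\eqref{eq:sys}--\eqref{eq:bc} with $\eps=1$. In particular $m$ divides $H_m$. We
identify the leading terms of $Z$.

The part of $H$ of degree at most $2$ in $(m,\tau)$ has the form
$c_1(y)+c_2(y)\tau+c_3(y)m^2$. By \eqref{eq:b1}, $c_1=0$ and $c_2+c_3=0$. By
\eqref{eq:s2} at $m=\tau=0$, $c_3=\eta(0,y)c_2$. Since $1+\eta(0)\ne0$, all three
coefficients vanish. So $H$ starts at degree $3$, and at $y=0$ its term of degree
$3$ has the form $c_4m^3$. By \eqref{eq:b5} and $\widehat N'(0)=0$, $U$ starts at
degree $1$, and at $y=0$ its term of degree $1$ vanishes. By \eqref{eq:b4},
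$\mu(0)=1$. Now \eqref{eq:b1}, and \eqref{eq:s2} with \eqref{eq:b2}, give
\[
 3c_4=\gamma-1-3\eta(0),\qquad 3c_4=\gamma-1-\beta\eta(0).
\]
Hence $\eta(0)=0$ and $c_4=(\gamma-1)/3$. By \eqref{eq:b3} and \eqref{eq:b2},
$p(0)$ and $k(0)$ have the values \eqref{eq:model}.

The coefficient of $Z$ with index $(n,\alpha)=(0,0)$ is therefore $\bar Z$.
Rescaling by $\eps$ multiplies the coefficient with index $(n,\alpha)$ by
$\eps^{n+|\alpha|}$, and gives a solution of $\cF(\eps,\cdot)=0$. By Cauchy's
estimates, the norms of the coefficients of $Z$ grow at most exponentially in
$n+|\alpha|$. The rescaled germ thus tends to $\bar Z$ in $\cX$. For small $\eps$
it lies in $\mathcal O$, and it equals $Z_\eps$.

\paragraph*{Item (i).} By \eqref{eq:ansatz}, $T$ has a nondegenerate minimum. For
small $\delta$, the particles heated before $t_*+\delta$ thus lie in a small ball
around $a_*$, and we extend $X$ by $X^-$ for all other labels. By
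Assumption~\ref{ass}(i) and the bound on $\nabla_av_0$, $X(t,\cdot)$ is a local
homeomorphism of $\R^d$ for $t<t_*+\delta$, if $\delta$ is small. It is proper,
since $X-a$ is bounded, so it is a global homeomorphism. The local solutions
therefore define a weak solution on $[0,t_*+\delta)\times\R^d$, with $v$ and $p$
bounded.

As in Lemma~\ref{lem:RH}, the left-hand side of \eqref{eq:entropy} is the
push-forward of the measure $j\,(\chi(pV^\gamma)-\chi(0))\dd m\dd y$ on the
interface, which is nonnegative. Near the caustic, \eqref{eq:mono} gives
\[
 \int\rho^r\dd z=\int\mu^rh_m^{1-r}\dd m\le C\int|m|^{2-2r}\dd m,
\]
and this is finite for $1\le r<3/2$.

\paragraph*{Item (ii).} The function $m^2(1+\eta)$ is strictly convex in $m$ near
the origin. So $T<t$ holds exactly when $t_0(y)<t$ and $m$ lies between two roots
$\pm(1+o(1))(t-t_0)^{1/2}$. Between them, $h_m=(\gamma-1+o(1))m^2$. Integration
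gives the thickness, with $c=2(\gamma-1)/3$ in the units of
Lemma~\ref{lem:chart}. With $z_0=h(t,0,y)$, $|z-z_0|$ is comparable to $|m|^3$ and
$\rho$ to $m^{-2}$. The function $t_0$ is defined by the cold flow alone.

\paragraph*{Item (iii).} At the origin, $w^-_m=h^-_{mt}=-1$ and
$V^-_{mm}=2(\gamma+2)$. Hence
\[
 p(0)=\frac12=\frac{(\gamma+2)(w^-_m)^2}{V^-_{mm}} .
\]
The last quotient has the dimension of a pressure and does not depend on the
scale of $m$, so it gives $p(0)$ in any units. At the origin, $\partial_m$ is a
multiple of $e\cdot\nabla_a$. Moreover $V^-=J/\rho_0$ vanishes there together with
its gradient in $a$, and $(\nabla_av_0)e=-e/t_*$. This gives \eqref{eq:pstar}.
\qed

\begin{remark}[Body forces]
The local existence and uniqueness statement remains true with an analytic
acceleration field $F(t,x)$, if Assumption~\ref{ass} is imposed on the Jacobian of
the accelerated cold flow. The proof of Lemma~\ref{lem:chart} is unchanged, and so
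are the jump relations. The force adds analytic terms with a factor $\eps$ to
$G'$, \eqref{eq:s1} and \eqref{eq:s5}, so $\cF(0,\cdot)$ is the same. For $d=1$,
$F$ may also depend on the label. This covers planar self-gravity, because the
particles keep their order.
\end{remark}

\section{An illustrative example}

Let $\rho_0=1$ and $v_0(a)=(0,-a_de^{-|a|^2})$. Then
$J=1-t(1-2a_d^2)e^{-|a|^2}$, and Assumption~\ref{ass} holds with $t_*=1$ and
$a_*=0$. The vectors $e$ and $\nu$ are vertical, and
$e\cdot\nabla_a^2J\,e=6$. With the unnormalized label $m=a_d$,
\[
 h^-=m-tm\,e^{-m^2-|y|^2},\qquad t_0(y)=e^{|y|^2}.
\]
For $t$ slightly above $1$, the rim is exactly the sphere $|y|^2=\ln t$, $z=0$.
The pressure at birth is $p_*=(\gamma+2)/6$. To leading order, the mass per unit
area $\Sigma$ and the thickness of the pancake are
\[
 \Sigma=2\Bigl(\frac{\gamma+2}{3}\,(t-t_0)\Bigr)^{1/2},\qquad
 z_2-z_1=\frac{2(\gamma-1)}{\gamma+2}
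 \Bigl(\frac{\gamma+2}{3}\,(t-t_0)\Bigr)^{3/2}.
\]
Sticky particles give $\Sigma=2(t-t_0)^{1/2}$ to leading order, and zero
thickness. These are the values of the two expressions at $\gamma=1$. For a
monatomic gas, $\gamma=5/3$, the pancake holds more mass per unit area by the
factor $\sqrt{11}/3$, because its shocks move out to meet the infalling gas.

\section{Conclusion}

A nondegenerate first caustic of an analytic cold flow is resolved by the Euler
equations without concentration of mass and without loss of energy. With one
material coordinate, the cusped rim and the surface of infinite density become
regular, and the two shocks join into one analytic interface. The dissipation of
acoustic energy at this interface determines every Taylor coefficient and gives
the convergence of the series.

Three questions remain open here. The first is the case of data that are only
smooth. The second is the limit of vanishing initial temperature, in which the
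pancake should arise from ordinary shock development. The third is self-gravity in
several dimensions, where the pancake acts on the cold zone, so that this zone can
no longer be solved first.

\appendix

\section{Construction of the adapted label}\label{app:chart}

Translate $(t_*,a_*)$ to the origin. Choose the frame so that $X^-$ and $X^-_t$
vanish there and the range of $\nabla_aX^-(0)$ is $\{z=0\}$. Let $X'$ denote the
first $d-1$ components of $X^-$. The kernel of $\nabla_aX'(0)$ is $\R e$. Hence,
for every analytic $\ell(a)$ with $\ell(0)=0$ and $e\cdot\nabla_a\ell(0)\ne0$, the
map $(t,a)\mapsto(t,\ell(a),X'(t,a))$ is an analytic chart. We fix the sign of
$\ell$ so that $\Delta=\det\partial(X',\ell)/\partial a>0$. In this chart
$z=h(t,\ell,y)$, with
\[
 h_\ell=J/\Delta,\qquad \rho h_\ell=\rho_0/\Delta,\qquad \nabla h(0)=0 .
\]
At the origin, $h_\ell$ vanishes together with its gradient in $(\ell,y)$, its
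Hessian in $(\ell,y)$ is positive definite, and $h_{\ell t}<0$.

The Jacobian of $(h_\ell,h_{\ell\ell})$ with respect to $(t,\ell)$ is thus
$h_{\ell t}h_{\ell\ell\ell}\ne0$ at the origin. So the set
$\{h_\ell=h_{\ell\ell}=0\}$ is an analytic graph $t=t_0(y)$, $\ell=\ell_0(y)$.
Differentiating $h_\ell=0$ along it, once and then twice, gives $\nabla t_0(0)=0$
and shows that $\nabla^2t_0(0)$ is positive definite. As a subset of the
$(t,a)$-space, this set does not depend on $\ell$, since a change of label is a
regular reparametrization at fixed $(t,y)$.

Let $a(y)$ be the particle at its point with parameter $y$. From
$X'(t_0(y),a(y))=y$ we get $\nabla_aX'(0)\nabla a(0)=\mathrm{Id}$. The points
$a(y)$ therefore form an analytic hypersurface transverse to $e$, which is a
single point if $d=1$. We choose the label $m$ to be an analytic defining function
of this hypersurface, with $\Delta>0$. Then $h^-_m=h^-_{mm}=0$ exactly on
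$\{m=0,\ t=t_0(y)\}$. Taylor's formula in $(m,t-t_0)$ gives
$h^-_m=m^2A-(t-t_0)B$, with $A(0),B(0)>0$.

Rescaling $m$ and the unit of length multiplies $(A(0),B(0))$ by
$(\lambda^3/L,\lambda/L)$, where $\lambda,L>0$ are arbitrary. We can thus arrange
that $A(0)=\gamma+2$ and $B(0)=1$. The unit of mass then gives $\mu^-(0)=1$. \qed

\section{Proof of the calculus lemma}\label{app:calc}

\paragraph*{Products.} Since $\sup_{[-1,1]}|f|\le C|f|_n$ uniformly in $n$,
\[
 |fg|_{n+n'}\le|f|_n\sup|g|+|g|_{n'}\sup|f|\le C|f|_n|g|_{n'} .
\]
The number $1/\omega_{n,\alpha}$ counts the words in $d$ letters with
multiplicities $(n,\alpha)$. Concatenation is injective, so
$\omega_{n+n',\alpha+\alpha'}\le\omega_{n,\alpha}\,\omega_{n',\alpha'}$. Together
with $n+n'+1\le(n+1)(n'+1)$, this proves the claim for $\cA_b^s$. Leibniz's rule
gives it for $\cB_b$. For $\cQ$, we use $(mfg)_\tau=(mf)_\tau g+f(mg)_\tau$ and,
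on homogeneous terms,
\[
 (n+n'+1)|mfg|_{n+n'}\le C(n+1)|mf|_n|g|_{n'}+C(n'+1)|f|_n|mg|_{n'} .
\]

\paragraph*{Inclusions and tangential derivatives.} Passing from $b+1$ to $b$
replaces $n$ by $n+1$. We have $|f|_{n+1}\le2|f|_n$ and
$\omega_{n+1,\alpha}\le\omega_{n,\alpha}$, and multiplication by $m$ is bounded
for $|\cdot|_n$. This gives the inclusions. As a map from $\cA_b^{s+1}$ to
$\cA_{b-1}^s$, $\partial_{y_i}$ sends the index $(n,\alpha)$ to
$(n+1,\alpha-\mathbf e_i)$, with the factor $\alpha_i$. It is bounded because
\[
 \alpha_i\,\omega_{n+1,\alpha-\mathbf e_i}=(n+1)\,\omega_{n,\alpha}
 \qquad(\alpha_i\ge1).
\]

\paragraph*{Traces.} We have
$f(1)^2\le C(\|f\|^2+\|f\|\,\|f_m\|)\le C|f|_n^2/(n+1)$. For $f\in\Pi_i$ with
$i=n+b\ge0$, $\tr f=f(1)m^i$, and $|m^i|_n$ is comparable to $(n+1)^{1/2}$. This
proves (c) for $\cA_b^s$. The case of $\cQ$ follows from $(mf)(1)=f(1)$.

\paragraph*{Integration.} Let $f\in\Pi_i$, $i=n+b\ge0$, and $F=If\in\Pi_{i+2}$. At
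$\tau=1$, Euler's identity gives
\[
 (i+2)F-mF_m=2f,\qquad F(\pm1)=0,\qquad |F_m(\pm1)|=2|f(1)| .
\]
Multiply the equation by $F$, and its derivative by $F_m$, and integrate. We get
\[
 \bigl(i+\tfrac52\bigr)\|F\|^2=2\int_{-1}^1fF\dd m,\qquad
 \bigl(i+\tfrac32\bigr)\|F_m\|^2=2\int_{-1}^1f_mF_m\dd m+4f(1)^2 .
\]
With the trace bound, these identities give $(n+1)|F|_n\le C|f|_n$, which is (d).

\paragraph*{Convergence.} A polynomial of degree at most $i$ that is bounded by
$1$ on $[-1,1]$ has coefficients of total size at most $C^{i+1}$. So, for
$f\in\Pi_{n+b}$ and complex $|m|\le r$, $|\tau|\le r^2$, we have
$|f(m,\tau)|\le C(Cr)^{n+b}|f|_n$. Since
$\omega_{n,\alpha}\ge d^{-n-|\alpha|}$, the series converge normally on a small
fixed polydisc, and their sums are bounded by a multiple of their norms. \qed

\begin{thebibliography}{99}\small
\bibitem{AABV} M.~O. Amirat, V.~Andrieu, M.~Bajodek and C.~Valentin. Boundary
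stabilization of a moving interface in a $2\times2$ weakly hyperbolic system of
balance laws: application to continuous sedimentation. arXiv:2610.41632, 2026.
\bibitem{ASZ} V.~I. Arnold, S.~F. Shandarin and Ya.~B. Zel'dovich. The large
scale structure of the universe I. \emph{Geophys. Astrophys. Fluid Dyn.} 20, 1982.
\bibitem{BaG} M.~S. Baouendi and C.~Goulaouic. Cauchy problems with characteristic
initial hypersurface. \emph{Comm. Pure Appl. Math.} 26, 1973.
\bibitem{BG} Y.~Brenier and E.~Grenier. Sticky particles and scalar conservation
laws. \emph{SIAM J. Numer. Anal.} 35, 1998.
\bibitem{BDSV} T.~Buckmaster, T.~D. Drivas, S.~Shkoller and V.~Vicol. Simultaneous
development of shocks and cusps for 2D Euler with azimuthal symmetry from smooth
data. \emph{Ann. PDE} 8, 2022.
\bibitem{C} D.~Christodoulou. \emph{The Shock Development Problem}. EMS, 2019.
\bibitem{CL} D.~Christodoulou and A.~Lisibach. Shock development in spherical
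symmetry. \emph{Ann. PDE} 2, 2016.
\bibitem{Ci} G.~Cialdea. Nonlinear stability of the Guderley imploding shock wave
in radial symmetry. arXiv:2610.01690, 2026.
\bibitem{CSV} G.~Cialdea, S.~Shkoller and V.~Vicol. Classical Euler flows generate
the strong Guderley imploding shock wave. arXiv:2510.19688, 2025.
\bibitem{ERS} W.~E, Yu.~G. Rykov and Ya.~G. Sinai. Generalized variational
principles, global weak solutions and behavior with random initial data for
systems of conservation laws arising in adhesion particle dynamics.
\emph{Comm. Math. Phys.} 177, 1996.
\bibitem{H} E.~Harabetian. A convergent series expansion for hyperbolic systems of
conservation laws. \emph{Trans. Amer. Math. Soc.} 294, 1986.
\bibitem{JLS} J.~Jang, J.~Liu and M.~Schrecker. On self-similar converging shock
waves. arXiv:2310.18483, 2023.
\bibitem{L} M.-P. Lebaud. Description de la formation d'un choc dans le
$p$-syst\`eme. \emph{J. Math. Pures Appl.} 73, 1994.
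\bibitem{LY} T.-T. Li and W.-C. Yu. \emph{Boundary Value Problems for Quasilinear
Hyperbolic Systems}. Duke University, 1985.
\bibitem{M} A.~Majda. The existence of multidimensional shock fronts.
\emph{Mem. Amer. Math. Soc.} 43, 1983.
\bibitem{ShZ} S.~F. Shandarin and Ya.~B. Zel'dovich. The large-scale structure of
the universe: turbulence, intermittency, structures in a self-gravitating medium.
\emph{Rev. Mod. Phys.} 61, 1989.
\bibitem{S} V.~P. Starr. A quasi-Lagrangian system of hydrodynamical equations.
\emph{J. Meteorol.} 2, 1945.
\bibitem{SZ} R.~A. Sunyaev and Ya.~B. Zel'dovich. Formation of clusters of
galaxies; protocluster fragmentation and intergalactic gas heating.
\emph{Astron. Astrophys.} 20, 1972.
\bibitem{W} C.~Wagschal. Le probl\`eme de Goursat non lin\'eaire.
\emph{J. Math. Pures Appl.} 58, 1979.
\bibitem{Y} H.~Yin. Formation and construction of a shock wave for 3-D
compressible Euler equations with the spherical initial data.
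\emph{Nagoya Math. J.} 175, 2004.
\bibitem{Z} Ya.~B. Zel'dovich. Gravitational instability: an approximate theory
for large density perturbations. \emph{Astron. Astrophys.} 5, 1970.
\end{thebibliography}

\end{document}
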